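\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\pr}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\bt}{\mathbf t}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Characterization of Dirichlet-to-Neumann maps in the plane for $L^p$ potentials, $p>1$}
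\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give necessary and sufficient conditions for an operator on the boundary of a bounded, smooth, simply connected planar domain to be the Dirichlet-to-Neumann map of $-\Delta+V$ with a complex-valued potential $V\in L^p$, $1<p<\infty$. They follow from a description of all Cauchy data spaces of Dirac operators with potentials in the scale-invariant class $L^2$. Multiplying a space of boundary values by Bukhgeim's quadratic exponentials generates a solution of the Davey--Stewartson~II system, with the large parameter as time. The space comes from a potential exactly when it tends to the free Cauchy data space and this solution has finite mass and finite Strichartz norm. The potential is then the scattering state of the solution. No smallness, reality or genericity is assumed.
\end{abstract}

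\section{Introduction}

\subsection{Setting and main results}

Let $\Omega\subset\C$ be bounded, smooth and simply connected, and let $V\in L^p(\Omega)$, $p>1$, be complex-valued. The notation $\Lambda_V$ will always imply that zero is not a Dirichlet eigenvalue of $-\Delta+V$. It stands for the Dirichlet-to-Neumann map,
\[
 \langle\Lambda_Vf,\varphi\rangle=\int_\Omega\nabla u_f\cdot\nabla\varphi+Vu_f\varphi,
 \qquad \varphi\in H^1(\Omega),
\]
where $u_f$ solves $(-\Delta+V)u=0$ and has trace $f\in H^{1/2}(\pr\Omega)$. All pairings are bilinear.

C\^arstea and Wang \cite{CW} and, independently, Feizmohammadi \cite{F} proved that $V\mapsto\Lambda_V$ is injective. In this paper we determine its range. A Riemann map $\phi$ preserves the pairing and replaces $V$ by $|\phi'|^2V\circ\phi$. We therefore take $\Omega$ to be the unit disc $\D$, with boundary $\T=\{e^{i\theta}\}$.

The answer is simplest for the Dirac system
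\begin{equation}\label{dirac}
 \db w=q_1v,\qquad \pr v=q_2w\qquad\text{in }\D,\qquad q=(q_1,q_2)\in L^2(\D)^2 .
\end{equation}
Put $H=L^2(\T)^2$. Let $H_+$ be the closed span of $(z^j,0)$ and $(0,\bar z^j)$, $j\ge0$, and let $H_-$ be its orthogonal complement. We identify elements of $H_+$ with their harmonic extensions. Solutions of \eqref{dirac} are taken in the space
\[
 \cY=H_++W^{1,4/3}(\D)^2,
\]
whose elements belong to $L^4(\D)^2$ and have traces in $H$. The \emph{Cauchy data space} $\cC_q\subset H$ is the set of traces of solutions. Thus $\cC_0=H_+$.

For $\tau\in\R$ and $k\in\C$ write
\[
 \Phi(z)=\tau z^2+kz,\qquad G_\Phi(w,v)=(e^{-\Phi}w,e^{-\bar\Phi}v).
\]
Let $W\subset H$ be any closed subspace. Suppose that $G_\Phi W$ is the graph of a bounded operator $X(\tau,k):H_+\to H_-$. We then denote by $b$ the coefficient of $(z^{-1},0)$ in $X(0,1)$, and by $c$ the coefficient of $(0,\bar z^{-1})$ in $X(1,0)$. Here $(0,1)$ and $(1,0)$ are the constant vectors in $H_+$. We put $\bt(\tau,k)=(b,c)$.

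\begin{dfn}
A closed subspace $W\subset H$ is \emph{admissible} if, for some $\tau_0$,
\begin{enumerate}
\item[(A1)] $G_\Phi W$ is such a graph for all $\tau\ge\tau_0$ and $k\in\C$, and $\|X(\tau,k)\|\to0$ as $\tau+|k|\to\infty$;
\item[(A2)] $\bt(\tau_0,\cdot)\in L^2(\C)$ and $\bt\in L^4([\tau_0,\infty)\times\C)$.
\end{enumerate}
\end{dfn}

Condition (A1) says that $G_\Phi W$ converges to $H_+$. It is a Carleman-type inequality for the boundary values. Condition (A2) restricts only the size of two matrix entries. To state the reconstruction formula, define
\begin{equation}\label{E}
 \cE(\tau)q(k)=\frac1\pi\int_\C\bigl(e^{\bar\Phi-\Phi}q_1,\;e^{\Phi-\bar\Phi}q_2\bigr)\,d^2z .
\end{equation}
In each component this is a unimodular multiplier followed by a Fourier transform, and $\cE(\tau)$ is unitary on $L^2(\C)^2$.

\begin{thm}\label{thm-dirac}
\begin{enumerate}
\item[(a)] A closed subspace $W\subset H$ equals $\cC_q$ for some $q\in L^2(\D)^2$ if and only if it is admissible.
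\item[(b)] In that case $q$, extended by zero, is equal to
\[
 q[W]:=\lim_{\tau\to\infty}\cE(\tau)^{-1}\bt(\tau,\cdot),\qquad\text{the limit being in }L^2(\C)^2 .
\]
\item[(c)] For every compact $\cQ\subset L^2(\D)^2$ there is $\mu$ such that, for $q,\tilde q\in\cQ$ and $\tau\ge\mu$,
\[
 \tfrac12\|q-\tilde q\|_{L^2}\le\|\bt_q(\tau,\cdot)-\bt_{\tilde q}(\tau,\cdot)\|_{L^2}\le\tfrac32\|q-\tilde q\|_{L^2}.
\]
\end{enumerate}
\end{thm}

We turn to the Schr\"odinger equation. Let $\Lambda:H^{1/2}(\T)\to H^{-1/2}(\T)$ be bounded and symmetric, and let $f_0\in C^\infty(\T)$ have no zeros. For $f\in C^\infty(\T)$ the equation
\begin{equation}\label{partner}
 \pr_\theta(f_0g)=f_0\Lambda f-f\Lambda f_0
\end{equation}
has a solution $g\in H^{1/2}(\T)$, since by symmetry the right side has mean zero. It is unique up to multiples of $1/f_0$. Let $W(\Lambda,f_0)$ be the closure in $H$ of the set of all the pairs $(f+ig,f-ig)$.

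\begin{thm}\label{thm-main}
Let $1<p<\infty$. A bounded operator $\Lambda:H^{1/2}(\T)\to H^{-1/2}(\T)$ equals $\Lambda_V$ for some $V\in L^p(\D)$ if and only if
\begin{enumerate}
\item[(i)] $\Lambda$ is symmetric, and $\langle(\Lambda-\Lambda_0)(e^{in\theta}f),e^{-in\theta}\rangle\to0$ as $n\to\infty$ for each $f\in C^\infty(\T)$;
\item[(ii)] $W=W(\Lambda,f_0)$ is admissible for some zero-free $f_0\in C^\infty(\T)$, and $q[W]\in W^{1,p}(\D)^2$.
\end{enumerate}
In that case $V=4(\pr q_1+q_1q_2)$, where $q=q[W]$.
\end{thm}

If $\Lambda=\Lambda_V$, any $f_0$ for which $u_{f_0}$ has no zeros will do. A suitable $f_0$ can be computed from $\Lambda$; see Section~\ref{sec-final}. No choice is involved in the next two statements. The first concerns Calder\'on's problem for complex conductivities.

\begin{cor}\label{cor-cond}
Let $1<p<\infty$ and let $\Lambda:H^{1/2}(\T)\to H^{-1/2}(\T)$ be bounded. The following are equivalent.
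\begin{enumerate}
\item[(i)] $\Lambda$ is the Dirichlet-to-Neumann map of $\nabla\cdot\gamma\nabla$ for some $\gamma\in W^{2,p}(\D;\C)$ which has no zeros, equals $1$ on $\T$, and has a uniquely solvable Dirichlet problem.
\item[(ii)] $\Lambda$ is symmetric, $\Lambda1=0$, and $W=W(\Lambda,1)$ is admissible with $q[W]\in W^{1,p}(\D)^2$.
\end{enumerate}
In that case $(\db\log\gamma,\pr\log\gamma)=2q[W]$.
\end{cor}

\begin{cor}\label{cor-L2}
Let $\Lambda:H^{1/2}(\T)\to H^{-1/2}(\T)$ be bounded and map $C^\infty(\T)$ into $L^2(\T)$. Let $W$ be the closure of the set of pairs $\bigl(f,\frac z2(\Lambda f+i\pr_\theta f)\bigr)$, $f\in C^\infty(\T)$. Then $\Lambda=\Lambda_V$ for some $V\in L^2(\D)$ if and only if $W$ is admissible and $q_1[W]=1$ in $\D$. In that case $V=4q_2[W]$.
\end{cor}

The criteria are asymptotic, and evaluating $X(\tau,k)$ requires solving a linear equation on $\T$. However, nothing is assumed about the solvability of an interior problem, or about a reconstructed potential reproducing the data. We do not treat multiply connected domains.

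\subsection{Background and related work}

Uniqueness in the plane is by now well understood. For positive conductivities it is due to Nachman \cite{N}, Brown and Uhlmann \cite{BU}, Astala and P\"aiv\"arinta \cite{AP}, and Nachman, Regev and Tataru \cite{NRT}, at various levels of regularity. Bukhgeim \cite{B} introduced quadratic phases to handle general potentials. The class $L^p$ was reached for $p>4/3$ by Bl\aa sten, Tzou and Wang \cite{BTW}, and for $p>1$ in \cite{CW,F}. Lakshtanov, Tejero and Vainberg \cite{LTV} applied quadratic phases to \eqref{dirac} and obtained uniqueness for complex Lipschitz conductivities. Reconstruction formulas appear in \cite{NS,AFR} under positive regularity assumptions, and in \cite{LV} for generic real $L^p$ potentials. All of these results start from data that are known to come from a coefficient.

Much less is known about which data occur. The model is the one-dimensional theorem of Gel'fand and Levitan \cite{GL}. Its conditions also include the convergence of a transform of the data, and the smoothness of the limit. Response matrices of planar resistor networks are characterized by signs of minors \cite{CGV,CIM}, and Ingerman and Morrow \cite{IM} proved the corresponding inequalities for positive conductivities. Such sign conditions are not available for complex coefficients. For Laplace--Beltrami operators on surfaces, without a potential, criteria were found by Henkin and Michel \cite{HM} and by Sharafutdinov \cite{Sh}. Novikov and Henkin \cite{NH} characterized multidimensional scattering data by means of $\db$-equations. We know of no earlier characterization of the Dirichlet-to-Neumann maps of general planar Schr\"odinger operators.

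The result closest to Theorem~\ref{thm-dirac} is the nonlinear Plancherel theorem of \cite{NRT}. When $q_2=\bar q_1$, it states that the scattering transform, which in our notation corresponds to $\tau=0$, is a diffeomorphism of $L^2(\C)$. It does not describe the boundary data that occur, and it uses the symmetry to exclude exceptional frequencies. Without the symmetry, solvability and square integrability at $\tau=0$ are not sufficient; see Remark~\ref{rem-lump}.

The link between \eqref{dirac} and the Davey--Stewartson~II (DS~II) system is classical \cite{FA,BC}. It is normally used to solve DS~II and to find its large-time behaviour, as in \cite{P,NRT}. We use it in the opposite direction, applying the perturbative theory of DS~II \cite{GS} to produce a potential. The way in which a subspace generates an integrable evolution comes from the theory of Sato and of Segal and Wilson \cite{SW}; see \cite{KL} for the two-component case. Equation \eqref{partner} is the boundary form of the Moutard transformation, whose effect on boundary maps is studied in \cite{NT}.

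\subsection{Strategy of the proof}

There are three steps.

\paragraph{The evolution of a subspace.}
Under (A1), the operator $X$ satisfies Riccati equations in $\tau$, $k$ and $\bar k$. They imply that $\bt$ solves DS~II with time $\tau$, whether or not $W$ comes from a potential. They also show that $\bt(\tau,\cdot)$, for a single $\tau$, determines $W$.

\paragraph{The potential as a scattering state.}
Condition (A2) makes $\bt$ scatter, and (A1) forces its scattering state $q$ to vanish outside $\D$. The space $\cC_q$ generates a second solution of DS~II, and we show that it has the same scattering state. By uniqueness in the final-value problem the two solutions agree. Hence $W=\cC_q$.

\paragraph{Symmetry and the Schr\"odinger reduction.}
System \eqref{dirac} is equivalent to a Schr\"odinger equation when the form $\alpha=q_1\,d\bar z+q_2\,dz$ is closed. Symmetry of $\Lambda$ says that $d\alpha$, together with a boundary term, annihilates the determinants of pairs of solutions. We prove that these determinants are complete. As in \cite{CW}, we truncate the Born series and treat the finitely many remaining terms separately.

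\subsection{Organization}

Section~\ref{sec-tools} collects the linear estimates. Section~\ref{sec-evol} studies an arbitrary admissible subspace. Section~\ref{sec-cgo} constructs complex geometrical optics (CGO) solutions and proves Theorem~\ref{thm-dirac}. Section~\ref{sec-red} prepares the Schr\"odinger reduction, and Section~\ref{sec-final} proves Theorem~\ref{thm-main} and the corollaries.

\section{Notation and elementary tools}\label{sec-tools}

\subsection{Standing notation}

We write $|\Phi|=|\tau|+|k|$ and
\[
 e_\Phi=e^{\Phi-\bar\Phi},\qquad q^\Phi=(e_{-\Phi}q_1,\;e_\Phi q_2).
\]
Then $|e_\Phi|=1$. The operator $G_\Phi$ preserves $\cY$ and maps solutions for $q$ onto solutions for $q^\Phi$. The symbols $\pr,\db$ act in $z$, while $\pr_k,\db_k$ act in $k=k_1+ik_2$. The orthogonal projections onto $H_\pm$ are $P_\pm$.

\subsection{Cauchy transforms}

Let $\db^{-1}$ and $\pr^{-1}$ be the convolutions with $1/(\pi z)$ and $1/(\pi\bar z)$. They map $L^{4/3}(\C)$ to $L^4(\C)$, and $L^s(\D)$ to $W^{1,s}(\D)$ for $1<s<\infty$; see \cite{AIM}. Functions in $W^{1,4/3}(\D)$ lie in $L^4(\D)$ and have traces in $L^2(\T)$. The Hardy space also embeds in $L^4(\D)$. For $F\in L^{4/3}(\D)$, expansion of the kernel and density give
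\begin{equation}\label{trace}
 \tr\db^{-1}F=\sum_{j\ge0}z^{-j-1}\,\frac1\pi\int_\D y^jF(y)\,d^2y,
\end{equation}
and the conjugate formula holds for $\pr^{-1}$.

The next lemma is proved by the usual splitting at the stationary point; compare \cite[Section~3]{CW}.

\begin{lem}\label{lem-osc}
If $\varphi\in C^1_c(\D)$ and $|\Phi|\ge1$, then
\[
 \|\pr^{-1}(e_{\pm\Phi}\varphi)\|_{L^4(\C)}+\|\db^{-1}(e_{\pm\Phi}\varphi)\|_{L^4(\C)}\le C|\Phi|^{-3/4}\|\varphi\|_{C^1}.
\]
\end{lem}

\begin{proof}
By conjugation and a change of sign it suffices to treat $\pr^{-1}(e_\Phi\varphi)$. Assume $\|\varphi\|_{C^1}\le1$. If $\Phi'$ has no zero on the support of $\varphi$, then
\begin{equation}\label{ibp}
 \pr^{-1}(e_\Phi\varphi)=e_\Phi\varphi/\Phi'-\pr^{-1}\bigl(e_\Phi\,\pr(\varphi/\Phi')\bigr).
\end{equation}
For $|k|\ge4|\tau|$ we have $|\Phi'|\ge|k|/2\ge|\Phi''|$ in $\D$, so \eqref{ibp} gives the bound $C/|k|$.

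Otherwise $|\tau|\ge|\Phi|/5$ and $\Phi'=2\tau(z-z_0)$ with $|z_0|\le2$. Split $\varphi$ by a cutoff at distance $\delta=|\tau|^{-1/2}$ from $z_0$. The inner piece has $L^{4/3}$ norm at most $C\delta^{3/2}$. For the outer piece, \eqref{ibp} gives the bound
\[
 C|\tau|^{-1}\bigl(\|z^{-1}\|_{L^4(|z|>\delta)}+\|z^{-2}\|_{L^{4/3}(|z|>\delta)}\bigr)\le C|\tau|^{-1}\delta^{-1/2}.
\]
Both bounds equal $C|\tau|^{-3/4}$.
\end{proof}

\subsection{The final-value problem for DS II}

Let $L=\db_k^2-\pr_k^2=i\pr_{k_1}\pr_{k_2}$. The two components of $\cE(\tau)q$ solve $\pr_\tau b=Lb$ and $\pr_\tau c=-Lc$. The group $e^{\tau L}$ is unitary on $L^2$ and maps $L^1$ to $L^\infty$ with norm $C/|\tau|$. It therefore satisfies the Strichartz estimates \cite{GS,KT}: for every interval $I$,
\begin{gather}
 \|\cE(\cdot)q\|_{L^4(\R\times\C)}\le C\|q\|_{L^2},\qquad
 \Bigl\|\int_I\cE(s)^{-1}F(s)\,ds\Bigr\|_{L^2}\le C\|F\|_{L^{4/3}(I\times\C)},\label{S1}\\
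 \Bigl\|\cE(\tau)\int_\tau^\infty\cE(s)^{-1}F(s)\,ds\Bigr\|_{L^4([\mu,\infty)\times\C)}\le C\|F\|_{L^{4/3}([\mu,\infty)\times\C)}.\label{S2}
\end{gather}

Write $\|\cdot\|_\mu$ for the norm of $L^4([\mu,\infty)\times\C)$. Let $B=\pr_k\db_k^{-1}$ be the Beurling transform, which is unitary on $L^2(\C)$. For $\bt=(b,c)$ put
\begin{gather*}
 U=(B-B^{-1})(bc),\qquad N(\bt)=(2Ub,-2Uc),\\
 \cJ(\bt)(\tau)=\cE(\tau)\int_\tau^\infty\cE(s)^{-1}N(\bt(s))\,ds .
\end{gather*}
H\"older's inequality and \eqref{S1}--\eqref{S2} give
\begin{equation}\label{J}
 \|\cJ(\bt)-\cJ(\tilde\bt)\|_\mu+\sup_{\tau\ge\mu}\|\cJ(\bt)(\tau)-\cJ(\tilde\bt)(\tau)\|_{L^2}
 \le C_0(\|\bt\|_\mu+\|\tilde\bt\|_\mu)^2\|\bt-\tilde\bt\|_\mu .
\end{equation}
The final-value problem with scattering state $q$ is
\begin{equation}\label{final}
 \bt(\tau)=\cE(\tau)q-\cJ(\bt)(\tau),\qquad\tau\ge\mu .
\end{equation}

\begin{lem}\label{lem-small}
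There is $\eta>0$ with the following property. Let $\bt,\tilde\bt$ have finite norm $\|\cdot\|_\mu$ and solve \eqref{final} with states $q,\tilde q\in L^2$. If $\|\cE q\|_\mu\le\eta$ and $\|\cE\tilde q\|_\mu\le\eta$, then $\|\bt-\tilde\bt\|_\mu\le C\|q-\tilde q\|_{L^2}$, and
\begin{equation}\label{lip}
 \|\bt(\tau)-\tilde\bt(\tau)-\cE(\tau)(q-\tilde q)\|_{L^2}\le\tfrac12\|q-\tilde q\|_{L^2},\qquad\tau\ge\mu .
\end{equation}
\end{lem}

\begin{proof}
The function $x(s)=\|\bt\|_s$ is continuous on $[\mu,\infty)$, tends to zero at infinity, and satisfies $x\le\eta+C_0x^3$. If $8C_0\eta^2<1$, it never equals $2\eta$. Hence $\|\bt\|_\mu\le2\eta$, and likewise for $\tilde\bt$. The right side of \eqref{J} is then at most $16C_0\eta^2\|\bt-\tilde\bt\|_\mu$. For small $\eta$, both assertions follow by subtracting the two equations and using \eqref{S1}.
\end{proof}

\section{The evolution of a boundary subspace}\label{sec-evol}

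In this section $W$ is any closed subspace satisfying (A1). No potential is assumed to exist.

\subsection{The Riccati equations}

The map $P_+G_\Phi:W\to H_+$ is invertible and smooth in $(\tau,k)$, and $I+X=G_\Phi(P_+G_\Phi|_W)^{-1}$. Thus $X$ is smooth, and by (A1) it is bounded on $[\tau_0,\infty)\times\C$. Its matrix entries are defined by
\[
 X(z^j,0)=\sum_{n\ge0}\bigl(a_{nj}z^{-n-1},\,c_{nj}\bar z^{-n-1}\bigr),\qquad
 X(0,\bar z^j)=\sum_{n\ge0}\bigl(b_{nj}z^{-n-1},\,d_{nj}\bar z^{-n-1}\bigr).
\]
Each entry is bounded by $\|X\|$. We omit the indices when both are zero, in agreement with the earlier definition of $b$ and $c$.

\begin{lem}\label{lem-ric}
For $n,j\ge0$,
\begin{align}
 \pr_ka_{nj}&=a_{n,j+1}+a_{n0}a_{0j}-a_{n+1,j},&
 \db_kd_{nj}&=d_{n,j+1}+d_{n0}d_{0j}-d_{n+1,j},\label{r1}\\
 \pr_kc_{nj}&=c_{n,j+1}+c_{n0}a_{0j},&
 \db_kb_{nj}&=b_{n,j+1}+b_{n0}d_{0j},\label{r2}\\
 \pr_kb_{nj}&=a_{n0}b_{0j}-b_{n+1,j},&
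 \db_kc_{nj}&=d_{n0}c_{0j}-c_{n+1,j},\label{r3}\\
 \pr_kd_{nj}&=c_{n0}b_{0j},&
 \db_ka_{nj}&=b_{n0}c_{0j}.\label{r4}
\end{align}
Moreover,
\begin{equation}\label{DS}
 \pr_\tau b=Lb+2(\pr_ka-\db_kd)\,b,\qquad \pr_\tau c=-Lc-2(\pr_ka-\db_kd)\,c .
\end{equation}
\end{lem}

\begin{proof}
Let $D$ be $\pr_k$, $\db_k$ or $\pr_\tau$. Then $DG_\Phi=-MG_\Phi$, where $M$ is multiplication by $\operatorname{diag}(z,0)$, $\operatorname{diag}(0,\bar z)$ or $\operatorname{diag}(z^2,\bar z^2)$, respectively.

Fix $h\in H_+$ and put $m=h+Xh$. The function $G_\Phi^{-1}m$ takes values in the closed complex subspace $W$, and so do its derivatives. Hence $Dm+Mm\in G_\Phi W$. Since $Dm=(DX)h\in H_-$, this means that
\begin{equation}\label{riccati}
 (DX)h=XP_+Mm-P_-Mm .
\end{equation}

Take $D=\pr_k$. For $h=(z^j,0)$ and $h=(0,\bar z^j)$, the vector $Mm$ is, respectively,
\[
 \Bigl(z^{j+1}+a_{0j}+\sum_na_{n+1,j}z^{-n-1},\,0\Bigr)\quad\text{and}\quad
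 \Bigl(b_{0j}+\sum_nb_{n+1,j}z^{-n-1},\,0\Bigr).
\]
This gives the left column of \eqref{r1}--\eqref{r4}. The right column follows by exchanging the two components. That exchange swaps $\pr_k$ with $\db_k$, $a$ with $d$, and $b$ with $c$.

Now take $D=\pr_\tau$ and $h=(0,1)$. Then $P_+Mm=(bz+b_{10},\,\bar z^2+d\bar z+d_{10})$. The coefficient of $(z^{-1},0)$ in \eqref{riccati} is
\begin{equation}\label{tau-b}
 \pr_\tau b=(ba_{01}+ab_{10}-b_{20})+(b_{02}+db_{01}+d_{10}b).
\end{equation}
Applying \eqref{r3} twice and then \eqref{r1}, we find
\[
 \pr_k^2b=b\,\pr_ka+(a^2-a_{10})b-ab_{10}+b_{20}=2b\,\pr_ka-(ba_{01}+ab_{10}-b_{20}).
\]
In the same way, \eqref{r2} and \eqref{r1} give
\[
 \db_k^2b=b\,\db_kd+(d^2+d_{01})b+db_{01}+b_{02}=2b\,\db_kd+(b_{02}+db_{01}+d_{10}b).
\]
Substitution in \eqref{tau-b} proves the equation for $b$. The equation for $c$ follows by the same exchange.
\end{proof}

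\begin{lem}\label{lem-rigid}
Let $W$ and $\widetilde W$ satisfy (A1). If $\bt(\tau,\cdot)=\tilde\bt(\tau,\cdot)$ for one $\tau$ at which (A1) applies to both, then $W=\widetilde W$.
\end{lem}

\begin{proof}
Fix this $\tau$, and suppose that $b_{n0}=\tilde b_{n0}$. By \eqref{r4}, $a_{n0}-\tilde a_{n0}$ is an entire function of $k$. It tends to zero at infinity, so it vanishes. Then \eqref{r3} gives $b_{n+1,0}=\tilde b_{n+1,0}$.

By induction, and by the same argument for $c$ and $d$, all entries with $j=0$ agree. Equations \eqref{r1} and \eqref{r2} express the entries with second index $j+1$ through those with second index at most $j$. Hence $X=\widetilde X$, and so $W=\widetilde W$.
\end{proof}

\subsection{The scattering state and its support}

\begin{prop}\label{prop-scat}
Let $W$ be admissible. Then the limit $q=q[W]$ exists in $L^2(\C)^2$ and vanishes outside $\D$. The function $\bt$ solves \eqref{final} with $\mu=\tau_0$.
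\end{prop}

\begin{proof}
\emph{Existence of the limit.}
By (A2), $bc\in L^2(\C)$ for almost every $\tau$. For such $\tau$, \eqref{r4} shows that $\pr_ka-B(bc)$ is entire. By \eqref{r1}, $\pr_ka$ is bounded and tends to zero at infinity, while $B(bc)\in L^2$. The mean value property therefore gives $\pr_ka=B(bc)$. Likewise $\db_kd=B^{-1}(bc)$. The nonlinear terms in \eqref{DS} are thus equal to $N(\bt)$, which belongs to $L^{4/3}([\tau_0,\infty)\times\C)$.

The functions $\bt$ and $\pr_\tau\bt$ are smooth and bounded. We may therefore integrate \eqref{DS} in the space of tempered distributions:
\[
 \cE(\tau)^{-1}\bt(\tau)=\cE(\tau_0)^{-1}\bt(\tau_0)+\int_{\tau_0}^\tau\cE(s)^{-1}N(\bt(s))\,ds .
\]
By (A2) and \eqref{S1}, the right side belongs to $L^2$ and converges there as $\tau\to\infty$. This proves the existence of $q$ and equation \eqref{final}.

\smallskip\noindent\emph{The support.}
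Let $\mathcal Ff(k)=\pi^{-1}\int e^{\bar k\bar z-kz}f\,d^2z$. This operator is unitary and satisfies $\mathcal F(zf)=-\pr_k\mathcal Ff$. Fix $\tau$ and put
\[
 \beta_n=\mathcal F^{-1}b_{n0},\qquad \rho_n=\mathcal F^{-1}(a_{n0}b).
\]
By \eqref{r3}, $\beta_{n+1}=z\beta_n+\rho_n$. Hence, as distributions on $\{|z|>1\}$,
\[
 z^{-n}\beta_n=\beta_0+\sum_{l<n}z^{-l-1}\rho_l .
\]
The functions $b_{n0}$ are bounded uniformly in $n$. For $\varphi\in C_0^\infty(\{|z|>1\})$ it follows that
\[
 |\langle z^{-n}\beta_n,\varphi\rangle|\le C\|\mathcal F(z^{-n}\varphi)\|_{L^1}\le C\|z^{-n}\varphi\|_{H^2}\longrightarrow0 .
\]
Also $\|\rho_l\|_{L^2}\le\sup_k\|X(\tau,k)\|\,\|b(\tau)\|_{L^2}$. Summing the geometric series, we obtain for every $\delta>0$
\[
 \|\beta_0\|_{L^2(|z|>1+\delta)}\le\delta^{-1}\sup_k\|X(\tau,k)\|\;\|b(\tau)\|_{L^2}.
\]
Let $\tau\to\infty$. The right side tends to zero by (A1), and $|\beta_0|\to|q_1|$ in $L^2$. So $q_1=0$ outside $\D$. The proof for $q_2$ uses the other half of \eqref{r3}.
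\end{proof}

\begin{rem}\label{rem-lump}
Let $W$ consist of the pairs $(r_1/z,\,r_2/\bar z)+h$ with $h=(h_1,h_2)\in H_+$, $r_1=h_2(0)$ and $r_2=-h_1(0)$. This is a point interaction at the origin. A direct calculation shows that $X(\tau,k)$ exists for all $(\tau,k)$, and that its only nonzero entries are
\[
 b=-c=\frac1{1+|k|^2},\qquad a=\bar d=\frac{-\bar k}{1+|k|^2}.
\]
Thus $\bt(\tau,\cdot)\in L^2$, and $X\to0$ as $k\to\infty$, for every $\tau$. But $\bt$ is the stationary lump solution of DS~II \cite{APP}, and $W$ is not admissible. The failure appears only in the limit $\tau\to\infty$.
\end{rem}

\section{The CGO solutions}\label{sec-cgo}

\subsection{Construction}

For $q\in L^2(\D)^2$ and $m=(m_1,m_2)$ define
\[
 K_\Phi m=\bigl(\db^{-1}(q_1^\Phi m_2),\;\pr^{-1}(q_2^\Phi m_1)\bigr).
\]
This operator maps $L^4(\D)^2$ to $W^{1,4/3}(\D)^2$ with norm at most $C\|q\|_{L^2}$. By \eqref{trace}, $\tr K_\Phi m\in H_-$. A function $m\in L^4(\D)^2$ is a solution in $\cY$ for the potential $q^\Phi$ if and only if
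\begin{equation}\label{LS}
 m=h+K_\Phi m\qquad\text{for some }h\in H_+ .
\end{equation}
In that case $h=P_+\tr m$.

\begin{lem}\label{lem-cgo}
Let $\cQ\subset L^2(\D)^2$ be compact. There is $R\ge1$ such that, for $q\in\cQ$ and $|\Phi|\ge R$, the operator $I-K_\Phi$ has a uniformly bounded inverse on $L^4(\D)^2$. The space $G_\Phi\cC_q$ is the graph of
\[
 X=\tr K_\Phi(I-K_\Phi)^{-1}|_{H_+}.
\]
For fixed $\Phi$ this operator is continuous in $q\in\cQ$, and $\|X\|\to0$ as $|\Phi|\to\infty$. In particular, $\cC_q$ is closed and satisfies (A1) with $\tau_0=R$, and a solution is determined by its trace.
\end{lem}

\begin{proof}
Consider the operators $F\mapsto\db^{-1}(e_{-\Phi}F)$ and $F\mapsto\pr^{-1}(e_\Phi F)$ from $L^{4/3}(\D)$ to $L^4(\D)$. Consider also their traces, with values in $L^2(\T)$. All four are uniformly bounded. They tend to zero on $C^1_c(\D)$ by Lemma~\ref{lem-osc}; for the traces, note that the transforms are then harmonic near $\T$. Hence they tend to zero uniformly on compact subsets of $L^{4/3}(\D)$.

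Multiplication by $q_j$ maps $\cY$ to $L^{4/3}$ with norm at most $C\|q_j\|_{L^2}$. It is compact when $q_j\in C_0^\infty(\D)$, by the theorems of Rellich and Montel. So the products $q_jm_l$, with $q\in\cQ$ and $\|m\|_\cY\le1$, form a precompact subset of $L^{4/3}$. Consequently, uniformly on $\cQ$,
\begin{equation}\label{Ksmall}
 \|K_\Phi\|_{\cY\to L^4}+\|\tr K_\Phi\|_{\cY\to H}\longrightarrow0\qquad(|\Phi|\to\infty).
\end{equation}

Since $K_\Phi:L^4\to\cY$ is uniformly bounded, $\|K_\Phi^2\|_{L^4\to L^4}\le\frac12$ for large $|\Phi|$. Then $(I-K_\Phi)^{-1}=(I+K_\Phi)(I-K_\Phi^2)^{-1}$. For each $h\in H_+$, equation \eqref{LS} has a unique solution, and $\|m\|_\cY\le C\|h\|_H$. Its trace is $h+Xh$, and \eqref{Ksmall} gives $\|X\|\to0$. Continuity in $q$ is clear from the formula for $X$.
\end{proof}

\begin{lem}\label{lem-smooth}
If $q\in\cQ$ belongs to $C_0^\infty(\D)^2$, then $\cC_q$ is admissible with $\tau_0=R$, and $q[\cC_q]=q$.
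\end{lem}

\begin{proof}
Let $m$ solve \eqref{LS} with $h=(0,1)$. Then $m-h=(I-K_\Phi)^{-1}K_\Phi h$, so Lemma~\ref{lem-osc} gives $\|m_1\|_{L^4}\le C_q|\Phi|^{-3/4}$. By \eqref{trace} and Fubini's theorem,
\[
 b=\frac1\pi\int q_1^\Phi m_2=\frac1\pi\int q_1^\Phi-\frac1\pi\int\pr^{-1}(q_1^\Phi)\,q_2^\Phi\,m_1 .
\]
The last integral is $O(|\Phi|^{-3/2})$, by H\"older's inequality and Lemma~\ref{lem-osc}. The same argument applies to $c$. Hence
\[
 |\bt(\tau,k)-\cE(\tau)q(k)|\le C_q(\tau+|k|)^{-3/2},\qquad\tau\ge R .
\]
The right side belongs to $L^4([R,\infty)\times\C)$, and its norm in $L^2(d^2k)$ is $O(\tau^{-1/2})$. Together with \eqref{S1}, this proves both assertions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-dirac}}

\emph{Necessity, and parts (b) and (c).}
Let $\cQ$ be compact. Choose bounded linear maps $\chi_n:L^2(\D)\to L^2(\D)$, with values in $C_0^\infty(\D)$, that converge strongly to the identity. The set $\cQ'=\cQ\cup\bigcup_n\chi_n\cQ$ is compact. Let $R$ be given by Lemma~\ref{lem-cgo} for $\cQ'$. By \eqref{S1} and compactness, there is $\mu\ge R$ such that $\|\cE q\|_\mu\le\eta$ for all $q\in\cQ'$.

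Fix $q\in\cQ$, and let $\bt_n$ correspond to $\chi_nq$. By Lemma~\ref{lem-smooth} and Proposition~\ref{prop-scat}, $\bt_n$ solves \eqref{final} with state $\chi_nq$. By Lemma~\ref{lem-small}, the sequence $\bt_n$ is Cauchy in the norm $\|\cdot\|_\mu$, and also in $L^2(\C)$ for each $\tau\ge\mu$. By Lemma~\ref{lem-cgo}, it converges pointwise to $\bt_q$.

Therefore $\cC_q$ satisfies (A2) with $\tau_0=\mu$, and so it is admissible. By \eqref{J}, $\bt_q$ solves \eqref{final} with state $q$, and $\|\cJ(\bt_q)(\tau)\|_{L^2}\to0$. This proves (b). Part (c) follows from \eqref{lip}, because $\cE(\tau)$ is unitary.

\smallskip\noindent\emph{Sufficiency.}
Let $W$ be admissible and put $q=q[W]$. By Proposition~\ref{prop-scat}, $q\in L^2(\D)^2$, and the function $\bt$ of $W$ solves \eqref{final} with state $q$. We have just shown that $\bt_q$ solves the same equation for large $\mu$. Increase $\mu$ until $\|\cE q\|_\mu\le\eta$. Then \eqref{lip} gives $\bt(\mu,\cdot)=\bt_q(\mu,\cdot)$, and Lemma~\ref{lem-rigid} gives $W=\cC_q$. \qed

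\begin{rem}
Substitute $k=-2\tau z_0$ and multiply by $2\tau e^{\tau(\bar z_0^2-z_0^2)}$. This is an isometry of $L^2$. It turns the first component of $\cE(\tau)q$ into the convolution of $q_1$ with $(2\tau/\pi)e^{\tau(\bar z^2-z^2)}$. The Fourier multiplier of this kernel is unimodular and tends to $1$. Part (b) therefore says that Bukhgeim's formula converges in norm:
\[
 2\tau e^{\tau(\bar z_0^2-z_0^2)}\,b(\tau,-2\tau z_0)\longrightarrow q_1(z_0)\qquad\text{in }L^2(\C).
\]
\end{rem}

\section{The Schr\"odinger reduction}\label{sec-red}

In this section $q\in W^{1,p}(\D)^2$. Lowering $p$ if necessary, we assume $1<p<2$, so that $q\in L^r$ with $r=2p/(2-p)>2$. Let $\cS$ be the space of solutions of \eqref{dirac} in $H^1(\D)^2$, and define
\[
 \Pi:\cS\to H^{1/2}(\T),\qquad \Pi(w,v)=\tfrac12\tr(w+v).
\]

\subsection{Solutions of finite energy}

\begin{lem}\label{lem-fred}
The traces of elements of $\cS$ form the space $\cC_q\cap H^{1/2}(\T)^2$, which is dense in $\cC_q$. The operator $\Pi$ is Fredholm of index one. If its range is dense, then $\dim\ker\Pi=1$ and $\Pi^{-1}(C^\infty(\T))$ is dense in $\cS$.
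\end{lem}

\begin{proof}
Multiplication by $q_j$ is compact from $H^1$ to $L^2$, so $K_\Phi$ is compact on $H^1(\D)^2$. For large $|\Phi|$, the operator $I-K_\Phi$ is injective by Lemma~\ref{lem-cgo}, hence invertible on $H^1(\D)^2$. The solution of \eqref{LS} is therefore in $H^1$ whenever $h$ has trace in $H^{1/2}$. This proves the first assertion. It also shows that the operator
\[
 D_q(w,v)=(\db w-q_1v,\;\pr v-q_2w)
\]
maps $H^1(\D)^2$ onto $L^2(\D)^2$.

Consider the map $(w,v)\mapsto\bigl(D_q(w,v),\frac12\tr(w+v)\bigr)$ from $H^1(\D)^2$ to $L^2(\D)^2\times H^{1/2}(\T)$. For $q=0$ it is onto, and its kernel is spanned by $(1,-1)$. For general $q$ it is a compact perturbation of that map, so it has index one. Since $D_q$ is onto, $\Pi$ is also Fredholm of index one.

If the range of $\Pi$ is dense, then $\Pi$ is onto and has a bounded right inverse. The last assertions follow.
\end{proof}

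We use the Hodge star with $*dz=-i\,dz$ and $*d\bar z=i\,d\bar z$. The following is the classical Moutard correspondence.

\begin{lem}\label{lem-moutard}
Let $\omega\in W^{2,p}(\D)$, $u_0=e^\omega$, $V=\Delta u_0/u_0$ and $q=(\db\omega,\pr\omega)$. For $u,g\in H^1(\D)$, the pair $(u+ig,u-ig)$ solves \eqref{dirac} if and only if
\begin{equation}\label{moutard}
 d(u_0g)=u_0*du-u*du_0 .
\end{equation}
Given $u$, such a function $g$ exists if and only if $(-\Delta+V)u=0$, and it is unique up to multiples of $1/u_0$. If $u_0$ has smooth trace, then on $\T$
\begin{equation}\label{moutard-bdry}
 \pr_\theta(u_0g)=u_0\,\pr_\nu u-u\,\pr_\nu u_0 .
\end{equation}
\end{lem}

\begin{proof}
The two equations in \eqref{dirac} can be rewritten as
\[
 \db(u_0g)=i(u_0\db u-u\db u_0),\qquad \pr(u_0g)=-i(u_0\pr u-u\pr u_0).
\]
Together they are \eqref{moutard}. The right side of \eqref{moutard} is a form with $L^2$ coefficients, and its differential is $u_0(\Delta u-Vu)\,d^2z$. Multiplication by $u_0$ is invertible on $H^1$ and on $H^1_0$. This proves the second assertion.

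For $\varphi\in C^\infty(\overline\D)$, Stokes' formula gives
\[
 \int_\T\varphi\,d(u_0g)=\int_\D\nabla\varphi\cdot(u_0\nabla u-u\nabla u_0)=\langle\pr_\nu u,u_0\varphi\rangle-\langle\pr_\nu u_0,u\varphi\rangle ,
\]
which is \eqref{moutard-bdry}.
\end{proof}

\subsection{Completeness of determinants}

For two solutions $(w^1,v^1)$ and $(w^2,v^2)$ put $\Theta=w^1v^2-v^1w^2$.

\begin{prop}\label{prop-complete}
Let $\kappa$ be a finite complex measure on $\overline\D$. If $\int\Theta\,d\kappa=0$ for all pairs of solutions in $W^{1,r}(\D)^2$, then $\kappa=0$.
\end{prop}

\begin{proof}
\emph{The Neumann tails.}
The operator $K_\Phi$ maps $C(\overline\D)^2$ to $W^{1,r}(\D)^2$, with a bound independent of $\Phi$. We claim that, for some $\epsilon>0$,
\begin{equation}\label{tail}
 \|K_\Phi^2\|_{C(\overline\D)\to C(\overline\D)}\le C|\Phi|^{-\epsilon},\qquad|\Phi|\ge1 .
\end{equation}
Let $\|m\|_\infty\le1$. The first component of $K_\Phi^2m$ is $\db^{-1}(e_{-\Phi}F)$, where $F=q_1\pr^{-1}(q_2^\Phi m_1)$ is bounded in $W^{1,p}(\D)$.

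Cut $F$ off at distance $2\delta$ from $\T$ and mollify at scale $\delta$. The resulting $F_\delta\in C^1_c(\D)$ satisfies $\|F_\delta\|_{C^1}\le C\delta^{-3}$ and $\|F-F_\delta\|_{L^1}\le C\delta^{1/2}$. Since $F$ is bounded in $L^2$, we also have $\|F-F_\delta\|_{L^{4/3}}\le C\delta^{1/4}$. Lemma~\ref{lem-osc} now gives
\[
 \|\db^{-1}(e_{-\Phi}F)\|_{L^4}\le C\bigl(\delta^{1/4}+\delta^{-3}|\Phi|^{-3/4}\bigr).
\]
Take $\delta$ to be a small negative power of $|\Phi|$. The function $\db^{-1}(e_{-\Phi}F)$ is bounded in $C^{1-2/r}(\overline\D)$, so interpolation gives a power decay in the uniform norm. The second component is treated in the same way. This proves \eqref{tail}.

For large $|\Phi|$ put
\[
 m=\sum_{j\ge0}K_\Phi^j(1,0),\qquad n=\sum_{j\ge0}K_{-\Phi}^j(0,1).
\]
Then $G_\Phi^{-1}m$ and $G_{-\Phi}^{-1}n$ are solutions in $W^{1,r}$. Their determinant is
\[
 \Theta=e_\Phi m_1n_2-e_{-\Phi}m_2n_1 .
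\]
By \eqref{tail}, we may truncate both series at a fixed order, changing $\Theta$ by $O(|\Phi|^{-2})$ uniformly on $\overline\D$. The truncated expression $\Theta^\flat$ is defined for every $\Phi$, and
\begin{equation}\label{trunc}
 \Bigl|\int\Theta^\flat\,d\kappa\Bigr|\le C(1+|\Phi|)^{-2}.
\end{equation}

\smallskip\noindent\emph{The fixed Born terms.}
Write $\xi=(\tau,k_1,k_2)\in\R^3$ and $Y(z)=2(\operatorname{Im}z^2,\operatorname{Im}z,\operatorname{Re}z)$. Then $e_\Phi=e^{i\xi\cdot Y}$. The leading term of $\int\Theta^\flat d\kappa$ is the Fourier transform of the push-forward $Y_*\kappa$.

Every other term contains at least two factors of $q$. It has the form
\[
 \iint e^{i\xi\cdot(\pm Y(x)\pm Y(y_1)\pm\dots\pm Y(y_l))}A(x,y)\,dy\,d\kappa(x),\qquad l\ge2 .
\]
Here $A$ is a product of Cauchy kernels and potentials, independent of $\xi$. Since $q\in L^r$ with $r>2$, we have $\sup_x\int|A(x,y)|\,dy<\infty$.

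The paraboloid $Y(\C)$ has non-parallel tangent planes at distinct points. Hence $(y_1,y_2)\mapsto\pm Y(y_1)\pm Y(y_2)$ is a submersion for $y_1\ne y_2$, and preimages of null sets under this map are null. By Fubini's theorem, the term above is therefore the Fourier transform of an absolutely continuous measure on $\R^3$.

It follows that $\int\Theta^\flat d\kappa$ is the Fourier transform of the sum of $Y_*\kappa$ and an $L^1$ function. By \eqref{trunc}, this transform belongs to $L^2(\R^3)$. So $Y_*\kappa$ is absolutely continuous. It is carried by a surface, and hence it vanishes. Since $Y$ is injective, $\kappa=0$.
\end{proof}

\section{Completion of the proof}\label{sec-final}

\begin{prop}\label{prop-equiv}
Let $1<p<\infty$, let $\Lambda:H^{1/2}(\T)\to H^{-1/2}(\T)$ be bounded and symmetric, and let $f_0\in C^\infty(\T)$ have no zeros. The following are equivalent.
\begin{enumerate}
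\item[(a)] $W=W(\Lambda,f_0)$ is admissible and $q[W]\in W^{1,p}(\D)^2$.
\item[(b)] There is $V\in L^p(\D)$ such that $\Lambda-\Lambda_V$ is multiplication by a distribution, and the solution $u_0=u_{f_0}$ has no zeros in $\overline\D$.
\end{enumerate}
In that case $q[W]=(\db u_0/u_0,\;\pr u_0/u_0)$.
\end{prop}

\begin{proof}
\emph{(b) implies (a).}
By elliptic regularity $u_0\in W^{2,p}(\D)$, so $u_0=e^\omega$ with $\omega\in W^{2,p}(\D)$. Put $q=(\db\omega,\pr\omega)$. A multiplication operator does not contribute to the right side of \eqref{partner}.

By Lemma~\ref{lem-moutard}, $\Pi$ is onto, and the pairs defining $W$ are exactly the traces of the elements of $\Pi^{-1}(C^\infty(\T))$. Lemma~\ref{lem-fred} gives $W=\cC_q$. Theorem~\ref{thm-dirac} then gives (a) and the formula for $q[W]$.

\smallskip\noindent\emph{(a) implies (b).}
By Theorem~\ref{thm-dirac}, $W=\cC_q$ with $q=q[W]$. By Lemma~\ref{lem-fred}, each pair $(f+ig,f-ig)$ given by \eqref{partner} is the trace of an element of $\cS$. Thus $\Pi$ has dense range, and $\ker\Pi$ is spanned by the solution with trace $(i/f_0,-i/f_0)$. These pairs therefore account for all of $\Pi^{-1}(C^\infty(\T))$, which is dense in $\cS$.

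Take two such solutions $(w^j,v^j)$, with boundary functions $f^j,g^j$. We compute
\[
 I=\int_\T w^1dw^2-v^1dv^2
\]
in two ways. On $\T$ we have $\Theta=2i(g^1f^2-f^1g^2)$. Moreover, \eqref{partner} reads
\[
 dg^j=\Bigl(\Lambda f^j-f^j\frac{\Lambda f_0}{f_0}\Bigr)d\theta-g^j\frac{df_0}{f_0}.
\]
Using the symmetry of $\Lambda$, we obtain
\[
 I=2i\int_\T f^1dg^2-f^2dg^1=\int_\T\Theta\,\frac{df_0}{f_0}.
\]

In the interior, \eqref{dirac} gives $\pr\Theta=v^2\pr w^1-v^1\pr w^2$ and $\db\Theta=w^1\db v^2-w^2\db v^1$. With $\alpha=q_1\,d\bar z+q_2\,dz$, it follows that
\[
 dw^1\wedge dw^2-dv^1\wedge dv^2=(q_1\pr\Theta-q_2\db\Theta)\,dz\wedge d\bar z=d\Theta\wedge\alpha .
\]
The form $\Theta\alpha$ has coefficients in $W^{1,1}$. Two applications of Stokes' formula give $I=\int_\T\Theta\alpha-\int_\D\Theta\,d\alpha$. Comparing the two expressions for $I$, we find
\begin{equation}\label{defect}
 \int_\D\Theta\,d\alpha+\int_\T\Theta\Bigl(\frac{df_0}{f_0}-\alpha\Bigr)=0 .
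\end{equation}
Both $d\alpha$ and the trace of $\alpha$ have $L^p$ coefficients. The space $H^1(\D)$ embeds in $L^s(\D)$ and in $L^s(\T)$ for every finite $s$. Hence \eqref{defect} extends by density to all pairs in $\cS$.

Proposition~\ref{prop-complete} now shows that $d\alpha=0$ in $\D$ and that $\alpha=df_0/f_0$ along $\T$. So $\alpha=d\omega$ for some $\omega\in W^{2,p}(\D)$ with $e^\omega=f_0$ on $\T$. Put
\[
 u_0=e^\omega,\qquad V=\Delta u_0/u_0=4(\pr q_1+q_1q_2)\in L^p(\D).
\]

Suppose that $u\in H^1_0(\D)$ solves $(-\Delta+V)u=0$. By Lemma~\ref{lem-moutard}, it gives an element $(u+ig,u-ig)$ of $\ker\Pi$. This kernel is spanned by $(i/u_0,-i/u_0)$, so $u=0$. Thus $\Lambda_V$ is defined. Finally, comparison of \eqref{partner} with \eqref{moutard-bdry} gives
\[
 f_0(\Lambda-\Lambda_V)f=f(\Lambda-\Lambda_V)f_0,\qquad f\in C^\infty(\T).
\]
So $\Lambda-\Lambda_V$ is a multiplication operator.
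\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\Lambda=\Lambda_V$, which is symmetric. If $h_f$ is the harmonic extension of $f$, then $u_f=h_f-(-\Delta+V)^{-1}(Vh_f)$. The Dirichlet inverse maps $L^p$ to $W^{2,p}\subset L^\infty$, so
\begin{equation}\label{sup}
 \|u_f\|_{L^\infty(\D)}\le C\|f\|_{L^\infty(\T)} .
\end{equation}
By Green's formula and dominated convergence,
\[
 \langle(\Lambda_V-\Lambda_0)(e^{in\theta}f),e^{-in\theta}\rangle=\int_\D V\,u_{e^{in\theta}f}\,\bar z^n\longrightarrow0 .
\]
This proves (i).

Extend $V$ by zero. For large $|k|$, the equation has a continuous solution $e^{kz}(1+\rho_k)$ in $\C$, with $\|\rho_k\|_{L^\infty}\to0$ as $k\to\infty$. Its trace is computed from $\Lambda_V$ by a boundary integral equation. These facts are in \cite[Lemma~1.3 and Theorem~5]{N}; see also \cite[Section~2]{F}. Fix $k$ with $\|\rho_k\|_{L^\infty}<1$, and let $f_0$ be a smooth function that is uniformly close to this trace. By \eqref{sup}, $u_{f_0}$ has no zeros. Proposition~\ref{prop-equiv} gives (ii).

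Conversely, assume (i) and (ii). Proposition~\ref{prop-equiv} gives $V=4(\pr q_1+q_1q_2)\in L^p(\D)$ such that $\Lambda-\Lambda_V$ is multiplication by a distribution $\varrho$. For smooth $f$ and every $n$,
\[
 \langle\varrho,f\rangle=\langle(\Lambda-\Lambda_V)(e^{in\theta}f),e^{-in\theta}\rangle .
\]
The right side tends to zero, because both $\Lambda$ and $\Lambda_V$ satisfy (i). Hence $\Lambda=\Lambda_V$. By \cite{CW,F}, no other potential in $L^p(\D)$ has this map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-cond}]
The conductivities in (i) are exactly the functions $\gamma=u_0^2$, where $u_0=u_1$ is the solution with boundary value $1$ for some $V\in L^p(\D)$ and has no zeros. The substitution $u\mapsto u/u_0$ shows that the boundary map of $\gamma$ is
\[
 f\mapsto\Lambda_Vf-f\Lambda_V1 .
\]
This is the only operator that annihilates constants and differs from $\Lambda_V$ by a multiplication operator. Now apply Proposition~\ref{prop-equiv} with $f_0=1$.
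\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-L2}]
For $q=(1,V/4)$, system \eqref{dirac} says that $v=\db w$ and $\Delta w=Vw$. If $(w,v)\in\cY$ is a solution with $w\in H^1$, Green's formula gives
\begin{equation}\label{green}
 \tr v=\tfrac z2(\pr_\nu w+i\pr_\theta w).
\end{equation}

Suppose that $\Lambda=\Lambda_V$ with $V\in L^2$. For smooth $f$ we have $u_f\in H^2(\D)$, so $W\subset\cC_q$. For the reverse inclusion, solve \eqref{LS} with polynomial $h$; by Lemma~\ref{lem-cgo}, the resulting traces are dense. We obtain successively $m_1\in W^{1,4}$, $m_2\in H^1$ and $m_1\in H^2$. The last step uses that $\db^{-1}$ maps $H^1(\D)$ to $H^2(\D)$. So $w=e^\Phi m_1$ lies in $H^2$, and it is the $H^2$ limit of solutions with smooth traces. Hence $W=\cC_q$, and Theorem~\ref{thm-dirac} applies.

Conversely, suppose that $W$ is admissible and $q[W]=(1,V/4)$ in $\D$. For each smooth $f$, Theorem~\ref{thm-dirac} gives a solution $(w,v)$ with trace $\bigl(f,\frac z2(\Lambda f+i\pr_\theta f)\bigr)$. By \eqref{trace}, the holomorphic function $w-\db^{-1}v$ has smooth trace, so $w\in H^1$. By \eqref{green}, its Cauchy data are $(f,\Lambda f)$.

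It remains to exclude a Dirichlet eigenfunction $u\in H^2\cap H^1_0$. Pairing $u$ with the solutions just found gives $\pr_\nu u=0$. Then $(u,\db u)$ solves \eqref{dirac} and has zero trace, so $u=0$ by Lemma~\ref{lem-cgo}. Therefore $\Lambda_V$ is defined and equals $\Lambda$.
\end{proof}

\end{document}
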